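\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\HH{{\mathbb H}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\Ocal{{\mathcal O}}
\def\Xcal{{\mathcal X}}
\def\Ycal{{\mathcal Y}}
\def\hfr{{\mathfrak h}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\ch}{ch}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Bundles of Algebraic Surfaces]{Note on Characteristic Classes\\
of Bundles of Algebraic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the signature classes of degree $4$ and $8$ do not vanish for
smooth bundles whose fibre is a complete intersection surface with $p_g>0$.
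It follows that no subgroup of finite index of the smooth mapping class group
of such a surface lifts to the diffeomorphism group.
\end{abstract}

\maketitle

\section{Introduction}
The subject of this note is the tautological (or generalized
Miller--Morita--Mumford) classes of smooth bundles whose fibre is the
four-manifold underlying a complex algebraic surface. Let $M$ be a closed
connected oriented smooth four-manifold, $\Diff(M)$ its group of orientation
preserving diffeomorphisms and $\Mod(M)=\pi_0\Diff(M)$ its smooth mapping
class group. A polynomial $c$ in the Euler class $e$ and the Pontryagin class
$p_1$ of the vertical tangent bundle gives, by integration over the fibre, a
class $\kappa_c\in H^*(B\Diff(M),\QQ)$. We write
$$
\ell_k=\kappa_{L_{k+1}}\in H^{4k}(B\Diff(M),\QQ)
$$
for the classes given by Hirzebruch's $L$-polynomials.

We prove that $\ell_1$ and $\ell_2$ are non-zero if $M$ is a complete
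intersection surface with $p_g>0$, an elliptic surface $E(n)$ with $n\geq 2$,
or a sufficiently ample divisor on any smooth projective threefold. We prove
the same for the connected sum of a surface of degree $d\geq5$ in $\PP^3$
with an arbitrary closed oriented four-manifold. For all these $M$ it follows
that $\Diff(M)\to\Mod(M)$ has no section over any subgroup of finite index.

These results extend to algebraic surfaces what is known for curves. In
large genus the tautological classes are non-zero by Miller and Morita, and
Morita combined this with Bott's vanishing theorem to prove his non-lifting
theorem, \cite{Mi,Mo}. For the lifting problem in higher dimensions see
\cite{MT}. In dimension four Morita's strategy was taken up by Giansiracusa
\cite{Gi} and completed for the K3 surface by Giansiracusa, Kupers and
Tshishiku \cite{GKT}, whose two proofs both rest on the period map for K3
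surfaces. Non-vanishing is also known after adding sufficiently many copies
of $S^2\times S^2$ to a simply connected manifold, \cite{GRW}. Finite groups
of mapping classes that do not lift are found in \cite{BK,FL,AB}, but a
subgroup of finite index need not contain them. As far as we know, the K3
surface was the only minimal surface with $p_g>0$ for which either of our
conclusions had been established.

The family of all smooth members of a linear system is of no use here, since
its classes $\ell_k$ vanish for $k>0$. We therefore admit rational double
points. The remaining members then have high codimension, and linear sections
give complete families on which the Hodge bundle has non-zero Chern classes.
For K3 surfaces this argument, and the calculation of tautological classes by
Riemann--Roch, are due to van der Geer and Katsura \cite{GK}. Such a family is
not a fibre bundle, and its local simultaneous resolutions need not glue. Our
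main step is to show that it can be replaced by a smooth bundle without
losing any rational cohomology of the base. For this we add a real parameter
that selects a Weyl chamber, a device familiar from the work of
Burns--Rapoport \cite{BR} and Kronheimer \cite{Kr} and from the moduli of
Einstein metrics used in \cite{Gi,GKT}. We do not know whether all $\ell_k$
are non-zero for surfaces of sufficiently high degree.

\section{The Parameter Space $B$}
Let $Y$ be a smooth connected complex projective threefold, embedded by a
very ample line bundle $A$. We consider a line bundle
$L=A^{\otimes r}\otimes G$ of one of two types:
\begin{enumerate}
\item[(I)] $r=3$ and $G$ is generated by global sections;
\item[(II)] $r=2$, $G$ is trivial and $Y$ is a complete intersection of at
least two quadrics.
\end{enumerate}
Then $L$ is very ample and its sections generate the $r$-jets at every point.
Let $B\subset |L|$ be the Zariski open set of surfaces with at most rational
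double points and let $h\in H^2(B,\QQ)$ be the hyperplane class.

\begin{proposition}\label{codim}
The complement of $B$ in $|L|$ has codimension at least $5$. Hence $B$
contains a linear subspace $\PP^4$, and $h^4\neq0$.
\end{proposition}

\begin{proof}
We begin with isolated singularities. An isolated singular point is of type
$A_n$ if its quadratic term has rank $\geq2$. It is of type $D_n$ if this term
has rank $1$ and the restriction of the cubic term to its kernel is not a
cube, where $0$ counts as a cube; see \cite{AGV}. The pairs
$(y,s)\in Y\times H^0(Y,L)$ with $s$ singular at $y$ and with quadratic term
of rank $\leq 1$ form an irreducible variety $I$ of codimension $4+3=7$. The
pairs that fail the above condition for $D_n$ form a closed subset
$I'\subset I$.

We have $I'\neq I$. This is clear for $r=3$. For $r=2$ we use that $Y$ is not
a linear space, so that there is a linear form $l_2$ which vanishes on $Y$ to
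order exactly two at some point $y$. Take $s=l_1^2+l_2l_3$ with $l_1,l_3$
general linear forms vanishing at $y$. The restricted cubic term is the
product of a non-zero quadratic form and a general linear form, hence is not a
cube. So $I'$ has codimension $\geq 8$ and its image in $H^0(Y,L)$ has
codimension $\geq5$.

Now let $Z\subset H^0(Y,L)$ be a component of the set of sections with a
singular locus of positive dimension. Choose an irreducible variety $J$ of
pairs $(y,s)$ with $s\in Z$ singular at $y$, dominating $Z$ with fibres $J_s$
of positive dimension. Differentiating the identity $s(y)=0$ along $J$ and
using $ds(y)=0$ we find $\dot s(y)=0$. By generic smoothness it follows that
for general $s\in Z$ the tangent space $T_sZ$ consists of sections vanishing
on $J_s$.

Suppose that $J_s$ contains an irreducible curve $C$ that is not a line. At a
smooth point of $C$ there are linear forms with orders of vanishing $0<i<j$,
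hence quadrics with the five orders $0,i,j,i+j,2j$. Multiplying these by a
section of $A^{\otimes (r-2)}\otimes G$ that is non-zero on $C$ we see that
$Z$ has codimension $\geq 5$.

Otherwise the general $s\in Z$ is singular along a line $C\subset Y$. For a
fixed line this imposes at least $3r+1$ conditions. Indeed, let $u,v$ be
linear forms giving coordinates on $C$, let $w_1,w_2$ be linear forms that
generate the ideal $I_C$ at the generic point of $C$, and let $g$ be a section
of $G$ that is non-zero on $C$. Then the sections $gu^iv^{r-i}$ and
$gw_ju^iv^{r-1-i}$ are independent modulo $I_C^2$. The normal bundle of $C$ is
$\Ocal(a)\oplus\Ocal(b)$ with $a,b\leq1$, and in case (II) adjunction gives
$a+b\leq0$. So the lines depend on at most $4$ parameters in case (I) and on
at most $2$ in case (II). The codimension of $Z$ is thus at least $10-4$ or
$7-2$ respectively.
\end{proof}

\section{Simultaneous resolution up to rational cohomology}
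We recall the theory of Brieskorn and Artin, \cite{Br,Ar}; see also
\cite{BR,Sl}. Let $X_0$ be a projective surface with rational double points
and $\tilde X_0$ its minimal resolution. The classes of the exceptional curves
are the simple roots of a root system in $H^2(\tilde X_0,\RR)$. Let $W$ be its
Weyl group and $\hfr$ its complex span. The product of the bases of the
semi-universal deformations of the singular points is the germ $(\hfr/W,0)$,
so a deformation of $X_0$ over a germ $S$ has a classifying map $S\to\hfr/W$.
A simultaneous resolution is a smooth proper family over $S$ with a map to the
given family which is the minimal resolution on each fibre. We use the
following facts.
\begin{enumerate}
\item[(a)] The isomorphism classes of simultaneous resolutions correspond
bijectively to the lifts $S\to\hfr$ of the classifying map.
\item[(b)] Over the locus of smooth fibres, the local system $H^2$ is the one
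associated with the $W$-cover $S\times_{\hfr/W}\hfr$ and the action of $W$ on
$H^2(\tilde X_0)$. A lift and the corresponding simultaneous resolution give
the same trivialization of it.
\item[(c)] In a simultaneous resolution over a small representative of $S$
the class of an exceptional curve in any fibre is a positive root.
\end{enumerate}

Now let $f:\Xcal\to B$ be any flat projective family of connected surfaces
with at most rational double points over a smooth connected variety, with
smooth general fibre $X$. Let $\Delta\subset B$ be the locus of singular
fibres. By (b) the local monodromy group at $b\in B$ is a subgroup of the Weyl
group $W_b$ of $X_b$. We call the family \emph{full} if it equals $W_b$ for
every $b$. This property is preserved by smooth base change and can be checked
after a smooth surjective base change.

\begin{lemma}\label{full}
The universal family over the space $B\subset |L|$ of Section 2 is full.
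\end{lemma}

\begin{proof}
Let $X_b$ be given by $s=0$ and choose a section $t$ that is non-zero at its
singular points. Arbitrarily close to $(s,t)$ there is a pair $(s',t')$ that
spans a Lefschetz pencil. Then $s'/t'$ is a Morsification of $s/t$ at each
singular point, and all its critical values are distinct. The members
$s'-\epsilon t'$ with $\epsilon$ small are close to $b$. So the local
monodromy group contains the reflections in a distinguished basis of vanishing
cycles of each singular point, and these generate $W_b$, see \cite{AGV}.
\end{proof}

Assume that $f$ is full. Put $\Lambda=H^2(X,\ZZ)/\text{torsion}$ and let
$\Gamma$ be the image of $\pi_1(B-\Delta)$ in ${\rm Aut}(\Lambda/3\Lambda)$.
Let $\nu:B'\to B$ be the normalization of $B$ in the corresponding
$\Gamma$-cover of $B-\Delta$. By Minkowski's lemma a finite group of
automorphisms of $\Lambda$ acts faithfully modulo $3$. Therefore the
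stabilizer in $\Gamma$ of a point $b'$ over $b$ is $W_b$, and the local
monodromy at $b'$ is trivial. As $B'$ is normal, the local system of real
second cohomology groups extends from $\nu^{-1}(B-\Delta)$ to a
$\Gamma$-equivariant flat vector bundle $\HH$ on $B'$.

Near $b'$ the $W_b$-cover in (b) is trivial, and by normality each of its
sections extends to a lift of the classifying map. So there are exactly
$|W_b|$ germs at $b'$ of simultaneous resolutions $\Ycal$ of
$\Xcal\times_BB'$. Each identifies $\HH_{b'}$ with $H^2(\tilde X_b,\RR)$ and
thus defines the open convex cone
$$
C(\Ycal)=\{\zeta\in\HH_{b'}:\ \zeta\cdot D>0
\text{ for every exceptional curve } D\subset\Ycal_{b'}\}.
$$
By (b) the map $\Ycal\mapsto C(\Ycal)$ is a bijection onto the set of chambers
of $W_b$ in $\HH_{b'}$. If $X_b$ is smooth the only chamber is $\HH_{b'}$.

Let $T'\subset\HH$ be the union of the chambers over all points $b'$. A point
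$(b',\zeta)$ of $T'$ selects a germ $\Ycal$, namely the one with
$\zeta\in C(\Ycal)$. Represent it over a small neighbourhood $U$ of $b'$ on
which $\HH$ is trivial. By (c) the set $U\times C(\Ycal)$ is contained in
$T'$, and each of its points $(u,\zeta')$ selects the germ of $\Ycal$ at $u$.
Hence $T'$ is open in $\HH$, and the pull backs of the families $\Ycal$ to the
open sets $U\times C(\Ycal)$ are locally isomorphic on the overlaps. An
isomorphism of simultaneous resolutions is unique, because it is the identity
over the dense set of smooth fibres. So these families glue to a
$\Gamma$-equivariant family over $T'$. By Ehresmann's theorem it is a fibre
bundle with structure group $\Diff(X)$. Since $W_b$ permutes the chambers
simply transitively, $\Gamma$ acts freely on $T'$. Dividing by $\Gamma$ we
obtain a smooth $X$-bundle
$$
\pi:E\to T=T'/\Gamma
$$
and a map $p:T\to B$. The fibre of $\pi$ over $t$ is $\tilde X_{p(t)}$.

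\begin{proposition}\label{inj}
For a full family the map $p^*:H^*(B,\QQ)\to H^*(T,\QQ)$ is injective.
\end{proposition}

\begin{proof}
Let $n$ be the rank of $\HH$, let $o$ be its rational orientation system and
let $q:T'\to B'$ be the projection. The fibres of $q$ are disjoint unions of
open convex sets. By base change for direct images with proper support,
$R^iq_!q^*o$ vanishes for $i\neq n$ and the stalk of $R^nq_!q^*o$ at $b'$ is
the permutation module on the set of chambers. The open inclusion
$T'\subset\HH$ and the Thom isomorphism give an equivariant map
$R^nq_!q^*o\to\QQ_{B'}$, which on a stalk is the sum of the coordinates. Apply
the exact functor $(\nu_*-)^{\Gamma}$. On the stalk at $b$ this amounts to
taking invariants under $W_b$. As $W_b$ is transitive on the chambers we get
an isomorphism of sheaves on $B$, and thus an isomorphism
$$
H_c^{i+n}(T',q^*o)^{\Gamma}\cong H_c^i(B,\QQ)
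$$
of modules over $H^*(B,\QQ)$. A class with $p^*\alpha=0$ acts as zero on the
left hand side. It then annihilates $H^*_c(B,\QQ)$, and $\alpha=0$ by
Poincar\'e duality on $B$.
\end{proof}

\section{Riemann--Roch applied to the bundle $E$}
For any smooth bundle of closed oriented four-manifolds the flat bundle $H^2$
splits as $H^+\oplus H^-$, with the intersection form positive definite on
$H^+$ and negative definite on $H^-$. The family signature theorem
\cite{At,RW} states that the fibre integral of
$\prod_{i=1}^2x_i/\tanh(x_i/2)$ equals $\ch(H^+_\CC)-\ch(H^-_\CC)$. Here
$x_1x_2=e$ and $x_1^2+x_2^2=p_1$. The rational Chern classes of a flat bundle
vanish, so that
\begin{equation}\label{sig}
\ell_k=2\cdot 4^k\ch_{2k}(H^+_\CC)\qquad (k\geq1).
\end{equation}

We apply this to the bundle $E\to T$ of a full family. The dimension of
$H^0(X_b,\omega_{X_b})=H^0(\tilde X_b,\Omega^2)$ is constant, so
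$F=f_*\omega_{\Xcal/B}$ is a vector bundle with these fibres. On a
simultaneous resolution $\Ycal\to U$ the pull back of $\omega_{\Xcal/B}$ is
$\omega_{\Ycal/U}$, since these line bundles on a normal space agree outside a
set of codimension two. Hence $p^*F$ is the bundle of holomorphic two-forms on
the fibres of $\pi$. A relatively ample class on $\Xcal$ gives a flat section
of $H^2$ of type $(1,1)$ and positive square. By the Hodge index theorem this
section and the real parts of the two-forms span a maximal positive subbundle.
So $H^+_\CC\cong p^*F\oplus p^*F^\vee\oplus\CC$, and we get the following.

\begin{proposition}\label{ell}
For $k\geq1$ we have $\ell_k(E)=4^{k+1}p^*\ch_{2k}(F)$.
\end{proposition}

For the family of Section 2, adjunction on $Y\times B$ and Kodaira vanishing
give an exact sequence
$$
0\to H^0(K_Y)\otimes\Ocal_B\to H^0(K_Y\otimes L)\otimes\Ocal_B(1)\to F\to
H^1(K_Y)\otimes\Ocal_B\to0.
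$$
With $N=h^0(Y,K_Y\otimes L)$, and writing $h$ for $p^*h$, we find
\begin{equation}\label{values}
\ell_1(E)=8N\,h^2,\qquad \ell_2(E)=\tfrac{8}{3}N\,h^4.
\end{equation}

Other tautological classes can be found from the Dolbeault operator, as was
done for K3 surfaces in \cite{GK}. We carry this out in degree $4$ for
$Y=\PP^3$ and $L=\Ocal(d)$ with $d\geq5$. Let $K$ be the first Chern class of
the vertical canonical bundle of $E$, so that $K^2=p_1+2e$. For $m\geq2$ the
$m$-th power of the canonical bundle of $\tilde X_b$ has the cohomology of
$\Ocal_{X_b}(m(d-4))$, which is concentrated in degree $0$. Its index bundle
is therefore $p^*f_*\omega^{\otimes m}_{\Xcal/B}$, and the index theorem for
families \cite{AS} reads
$$
\pi_*\bigl(\exp((m-\tfrac12)K)\,\hat A\bigr)=
\binom{m(d-4)+3}{3}\exp(mh)-\binom{m(d-4)-d+3}{3}\exp((m-1)h)
$$
with $\hat A=1-p_1/24+(7p_1^2-4e^2)/5760+\cdots$. In degree $4$ both sides are
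even polynomials in $m-\frac12$, and comparing coefficients gives
\begin{align*}
\pi_*(K^4)&=(d-4)^2(10d-16)\,h^2,\\
\pi_*(K^2p_1)&=-(10d^3-48d^2+36d+32)\,h^2,\\
\pi_*(7p_1^2-4e^2)&=30(d^3-4d)\,h^2.
\end{align*}
The solution of these equations is as follows.
$$
\begin{array}{c|c}
c&\kappa_c(E)/h^2\\ \hline
e^2&10d^3-56d^2+100d-56\\
ep_1&-10d^3+40d^2-38d\\
p_1^2&10d^3-32d^2+40d-32
\end{array}
$$
For $L_2=(7e^2-p_1^2)/45$ the table yields $8\binom{d-1}{3}$, in accordance
with \eqref{values}. Substituting $d=4$ in the first line returns the number
$88$ of \cite{GK}.

\section{Non-vanishing of tautological classes and the lifting problem}

\begin{theorem}\label{main}
Let $(Y,L)$ be of type {\rm (I)} or {\rm (II)} with
$H^0(Y,K_Y\otimes L)\neq0$, and let $X\in|L|$ be smooth. Then $\ell_1$ and
$\ell_2$ are non-zero in $H^*(B\Diff(X),\QQ)$. In particular this holds for
every smooth complete intersection surface with $p_g>0$ and for the elliptic
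surfaces $E(n)$ with $n\geq2$.
\end{theorem}

\begin{proof}
By Lemma \ref{full} and Propositions \ref{codim} and \ref{inj} the classes
$h^2$ and $h^4$ are non-zero on $T$. The first statement now follows from
\eqref{values}.

The diffeomorphism type of a complete intersection depends only on its
multidegree $2\leq d_1\leq\dots\leq d_c$. So we may assume that the first
$c-1$ equations define a smooth threefold $Y$, and we put $L=\Ocal(d_c)$. The
condition $p_g>0$ says that $K_Y\otimes L=\Ocal(j)$ with $j\geq0$. If
$d_c\geq3$ we are in case (I). If $d_c=2$ this condition forces $c\geq3$ and
we are in case (II). Finally, $E(2)$ is diffeomorphic to a quartic, and for
$n\geq3$ we realize $E(n)$ as a divisor of bidegree $(3,n)$ on
$\PP^2\times\PP^1$. This is of type (I) with $K_Y\otimes L=\Ocal(0,n-2)$.
\end{proof}

In the same way the table shows that $\kappa_{e^2}$, $\kappa_{ep_1}$ and
$\kappa_{p_1^2}$ are all non-zero for a smooth surface $X_d\subset\PP^3$ of
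degree $d\geq5$. For these surfaces we can also keep a disc fixed.

\begin{theorem}\label{disc}
For $d\geq5$ the classes $\ell_1$ and $\ell_2$ are non-zero on the classifying
space of the group of diffeomorphisms of $X_d$ that fix a disc $D^4$
pointwise. They are non-zero in $H^*(B\Diff(X_d\#M'),\QQ)$ for every closed
connected oriented four-manifold $M'$.
\end{theorem}

\begin{proof}
Let $V$ be the space of forms
$$
\Phi=x_0^{d-1}x_3+\sum_{j=2}^d x_0^{d-j}\Phi_j(x_1,x_2,x_3)
$$
with $\Phi_j$ homogeneous of degree $j$. Let $V^\circ\subset V$ be the open
set where the surface has at most rational double points. The group
${\rm GL}_4$ is transitive on the pairs consisting of a point $y\in\PP^3$ and
a non-zero $1$-jet of $\Ocal(d)$ vanishing at $y$. Therefore
${\rm GL}_4\times V$ is a fibre bundle over the variety of pairs $(\Phi,y)$
with $\Phi$ any form of degree $d$, $\Phi(y)=0$ and $d\Phi(y)\neq0$. This
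variety is smooth over $|\Ocal(d)|$, hence so is ${\rm GL}_4\times V$. By
Proposition \ref{codim} and Lemma \ref{full} the set $V-V^\circ$ has
codimension $\geq5$ and the family over $V^\circ$ is full.

Let $t\in\CC^*$ act on $\PP^3$ by multiplying $x_3$ by $t$, and on $V$ by
$\Phi\mapsto t\,\Phi(x_0,x_1,x_2,t^{-1}x_3)$. The action is linear in the
$\Phi_j$ and preserves the universal surface. We thus get a full family over
$$
B=\bigl(V^\circ\times(\CC^5-\{0\})\bigr)/\CC^* .
$$
This is the complement of a closed subset of codimension $\geq5$ in a vector
bundle over $\PP^4$. So the hyperplane class $h$ of $\PP^4$ has $h^4\neq0$ on
$B$.

Over $V^\circ$ the Hodge bundle has as a basis the residues of the forms
$\mu\,\Omega/\Phi$, with $\mu$ a monomial of degree $d-4$ and
$\Omega=\sum(-1)^ix_i\,dx_0\cdots\widehat{dx_i}\cdots dx_3$. The form
$\Omega/\Phi$ is invariant under $\CC^*$, so the weight of a basis element is
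the exponent of $x_3$ in $\mu$. Hence
$$
\ch_{2k}(F)=\frac{h^{2k}}{(2k)!}\sum_{j=0}^{d-4}j^{2k}\binom{d-2-j}{2},
$$
which is non-zero for $k=1,2$ because $d\geq5$. By Propositions \ref{inj} and
\ref{ell} the classes $\ell_1$ and $\ell_2$ of the associated bundle $E\to T$
are non-zero.

The point $(1:0:0:0)$ is a smooth point of every surface in the family and
defines a section of $E$. Along it the differentials of the invariant
functions $x_1/x_0$ and $x_2/x_0$ trivialize the vertical cotangent bundle. So
$E$ contains a trivial disc bundle, which proves the first statement. Using
this disc bundle we form the fibrewise connected sum with $T\times M'$. This
adds a trivial summand to $H^+$, and by \eqref{sig} it does not change
$\ell_1$ or $\ell_2$.
\end{proof}

\begin{corollary}\label{nielsen}
Let $M$ be one of the surfaces of Theorem \ref{main} or a connected sum
$X_d\#M'$ with $d\geq5$. Then no subgroup of finite index of $\Mod(M)$ lifts
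to $\Diff(M)$.
\end{corollary}

\begin{proof}
We follow \cite{Mo,Gi}. By \eqref{sig} the class $\ell_2$ depends only on the
flat bundle $H^2$ with its intersection form. It is thus the pull back of a
class in $H^8(\Mod(M),\QQ)$, which is non-zero by the theorems. By transfer it
stays non-zero on a subgroup $\Pi$ of finite index, and by Thom's theorem it
is then non-zero on some closed oriented $8$-manifold $S\to B\Pi$. A lift of
$\Pi$ would give a flat $M$-bundle over $S$ with $\ell_2\neq0$. Its vertical
tangent bundle is the normal bundle of a foliation of codimension $4$. By
Bott's theorem \cite{Bo} all polynomials of degree $>8$ in the real Pontryagin
classes of this bundle vanish. Since $L_3$ has degree $12$ we get $\ell_2=0$,
a contradiction.
\end{proof}

\begin{corollary}
Every such $M$ is the fibre of a smooth bundle $P\to S$ over a closed oriented
four-manifold with ${\rm sign}(P)\neq{\rm sign}(M)\,{\rm sign}(S)$.
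\end{corollary}

Indeed, the difference of the two sides is $\int_S\ell_1$.

For the surfaces of Theorem \ref{main} the obstruction already lives on the
monodromy group of the linear system, that is, on the image of
$\pi_1(B-\Delta)$ in $\Mod(X)$. The reason is that $p^{-1}(B-\Delta)$ is a
vector bundle over $B-\Delta$, and by the normality of $B'$ its fundamental
group maps onto that of $T$. So the proof of Corollary \ref{nielsen} shows
that no subgroup of finite index of the monodromy group lifts either.

For $d=4$ all weights in the proof of Theorem \ref{disc} are zero. The
question raised in \cite{GKT}, whether the $\ell_k$ survive for a K3 surface
with a fixed disc, is therefore not answered by our argument.

\begin{thebibliography}{GRW}

\bibitem[AB]{AB} M. Arabadji, R. I. Baykur:
Nielsen realization in dimension four and projective twists.
arXiv:2304.10399.

\bibitem[AGV]{AGV} V. I. Arnold, S. M. Gusein-Zade, A. N. Varchenko:
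\emph{Singularities of Differentiable Maps}, I, II.
Birkh\"auser, 1985, 1988.

\bibitem[Ar]{Ar} M. Artin:
Algebraic construction of Brieskorn's resolutions.
J. Algebra 29 (1974), 330--348.

\bibitem[At]{At} M. F. Atiyah:
The signature of fibre-bundles.
In: Global Analysis, Univ. Tokyo Press, 1969, 73--84.

\bibitem[AS]{AS} M. F. Atiyah, I. M. Singer:
The index of elliptic operators IV.
Ann. of Math. 93 (1971), 119--138.

\bibitem[BK]{BK} D. Baraglia, H. Konno:
A note on the Nielsen realization problem for K3 surfaces.
Proc. Amer. Math. Soc. 151 (2023).

\bibitem[Bo]{Bo} R. Bott:
On a topological obstruction to integrability.
Proc. Sympos. Pure Math. 16 (1970), 127--131.

\bibitem[Br]{Br} E. Brieskorn:
Singular elements of semi-simple algebraic groups.
Actes du Congr\`es International des Math\'ematiciens (Nice, 1970), Tome 2,
279--284.

\bibitem[BR]{BR} D. Burns, M. Rapoport:
On the Torelli problem for k\"ahlerian K-3 surfaces.
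Ann. Sci. \'Ecole Norm. Sup. 8 (1975), 235--273.

\bibitem[FL]{FL} B. Farb, E. Looijenga:
The Nielsen realization problem for K3 surfaces.
J. Differential Geom. 127 (2024).

\bibitem[GRW]{GRW} S. Galatius, O. Randal-Williams:
Homological stability for moduli spaces of high dimensional manifolds II.
Ann. of Math. 186 (2017), 127--204.

\bibitem[GK]{GK} G. van der Geer, T. Katsura:
Note on tautological classes of moduli of K3 surfaces.
Mosc. Math. J. 5 (2005), 775--779.

\bibitem[Gi]{Gi} J. Giansiracusa:
The diffeomorphism group of a K3 surface and Nielsen realization.
J. London Math. Soc. 79 (2009), 701--718. See \cite{GKT} for a correction.

\bibitem[GKT]{GKT} J. Giansiracusa, A. Kupers, B. Tshishiku:
Characteristic classes of bundles of K3 manifolds and the Nielsen realization
problem. Tunisian J. Math. 3 (2021), 75--92.

\bibitem[Kr]{Kr} P. B. Kronheimer:
The construction of ALE spaces as hyper-K\"ahler quotients.
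J. Differential Geom. 29 (1989), 665--683.

\bibitem[MT]{MT} K. Mann, B. Tshishiku:
Realization problems for diffeomorphism groups.
In: Breadth in Contemporary Topology, Amer. Math. Soc., 2019, 131--156.

\bibitem[Mi]{Mi} E. Y. Miller:
The homology of the mapping class group.
J. Differential Geom. 24 (1986), 1--14.

\bibitem[Mo]{Mo} S. Morita:
Characteristic classes of surface bundles.
Invent. Math. 90 (1987), 551--577.

\bibitem[RW]{RW} O. Randal-Williams:
The family signature theorem. arXiv:2204.11696.

\bibitem[Sl]{Sl} P. Slodowy:
\emph{Simple Singularities and Simple Algebraic Groups}.
Lecture Notes in Math. 815, Springer, 1980.

\end{thebibliography}

\end{document}
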